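\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb,fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}{Claim}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\sm}{\setminus}
\newcommand{\tmix}{t_{\mathrm{mix}}}

\title{The antiferromagnetic Potts threshold and\\ non-frozen $(\Delta+1)$-colourings of bounded degree graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a graph with $n$ vertices and maximum degree at most $\Delta$. The antiferromagnetic Potts model gives an assignment of $k$ colours to the vertices a factor $\beta<1$ for each monochromatic edge, so that $\beta=0$ selects the proper colourings. Mizgerd recently proved that Glauber dynamics mixes rapidly on proper colourings if $k\geq\Delta+2$. With fewer colours the chain can freeze, unless one takes $\beta>0$ or discards the frozen colourings.

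We treat both options, for every fixed $\Delta\geq3$. For $\beta>0$, we show that Glauber dynamics mixes in time $O(n\log n)$ if $k>(1-\beta)\Delta$, and in polynomial time if $k=(1-\beta)\Delta$. This is the entire uniqueness regime of the $\Delta$-regular tree. Together with known hardness results, it determines the exact threshold for approximating the Potts partition function. For $\beta=0$, we show that Glauber dynamics mixes in time $O(n^2)$ on the non-frozen $(\Delta+1)$-colourings of every connected graph. This answers a question of Bonamy, Bousquet and Perarnau for bounded degree, and matches their lower bound.
\end{abstract}

\section{Introduction}

Our graphs are finite and simple. We let $G=(V,E)$ have $n\geq2$ vertices and maximum degree at most $\Delta$, and we let $k\geq3$ be the number of colours. A \emph{configuration} is a map $\sigma:V\to[k]$, and $m(\sigma)$ is its number of monochromatic edges. A \emph{colouring} is a configuration with $m(\sigma)=0$. For $0\leq\beta<1$, the \emph{antiferromagnetic Potts model} is the distribution
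\[
\mu(\sigma)=\frac{\beta^{m(\sigma)}}{Z(G)},\qquad Z(G)=\sum_\sigma\beta^{m(\sigma)},
\]
with $0^0=1$. At $\beta=0$ (zero temperature) it is the uniform distribution on colourings.

For two spins, approximating the partition function of such a model becomes hard at the point where the infinite $\Delta$-regular tree loses uniqueness of its Gibbs measure~\cite{SST,SlySun}. The same has long been expected for more spins. For $0<\beta<1$, uniqueness holds on the tree if and only if
\[
k\geq(1-\beta)\Delta,
\]
by work of Wu, Xu and Yang~\cite{WXY} completing that of~\cite{BBBR}. If $k<(1-\beta)\Delta$, then $Z(G)$ has no fully polynomial randomised approximation scheme (FPRAS) unless $\mathrm{NP}=\mathrm{RP}$. This was shown for even $k$ in~\cite{GSV}, and for all $k\geq3$ by Galanis, Guo, He, \v{S}tefankovi\v{c} and Vigoda~\cite{GGHSV}. That efficient algorithms exist throughout the uniqueness regime is a folklore conjecture, recorded as open in~\cite{WXY}.

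\paragraph*{Glauber dynamics.}
The natural sampler for $\mu$ is the Markov chain that repeats two operations:
\begin{itemize}
\item[1)] pick a uniformly random vertex $v$;
\item[2)] resample the colour of $v$ from $\mu$, conditioned on all other colours.
\end{itemize}
For $\beta=0$, polynomial mixing was proved for $k>2\Delta$ by Jerrum~\cite{Jerrum} and for $k>11\Delta/6$ by Vigoda~\cite{Vigoda}. Jerrum's conjecture that $\Delta+2$ colours suffice has just been proved by Mizgerd~\cite{Miz}, who also reports an independent proof by Shao and Shi. For $\beta>0$, the strongest result we know on general graphs is that of Boban et al.~\cite{Boban}. They obtain mixing time $O(n\log n)$ if $k\geq(1+\delta)(1-\beta)\Delta$ and $\Delta$ is large in terms of $\beta$ and $\delta$. This leaves out both small degrees and a window around the threshold.

At $\beta=0$ and $k=\Delta+1$ the chain need not be irreducible. A vertex is \emph{frozen} if its closed neighbourhood contains all $k$ colours, and a colouring is \emph{frozen} if all its vertices are. Feghali, Johnson and Paulusma~\cite{FJP} proved that the non-frozen colourings form a single communicating class when $G$ is connected and $\Delta\geq3$. Bonamy, Bousquet and Perarnau~\cite{BBP} showed that frozen colourings are exponentially rare, and asked whether the dynamics mixes rapidly on this class. They also gave examples with mixing time at least $n^2/(8(\Delta+1))$. The class is now known to have linear diameter for fixed $\Delta$~\cite{BFHR}, and its connectivity extends to list colourings~\cite{CCCHK}. These results do not give a polynomial bound on the mixing time.

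Two questions therefore remain below $\Delta+2$ colours. Does the dynamics mix rapidly up to the uniqueness threshold at positive temperature? Does it mix rapidly on the non-frozen $(\Delta+1)$-colourings at zero temperature?

\paragraph*{Results.}
Our main theorem answers the first question.

\begin{theorem}\label{thm:potts}
Let $k,\Delta\geq3$ and $0<\beta<1$. On every graph with $n$ vertices and maximum degree at most $\Delta$, Glauber dynamics for the antiferromagnetic Potts model has mixing time
\begin{itemize}
\item[(a)] $O(n\log n)$, if $k>(1-\beta)\Delta$;
\item[(b)] $O\big(n^{2+4(k-1)/\beta}\big)$, if $k=(1-\beta)\Delta$.
\end{itemize}
The implied constants depend only on $k$, $\Delta$ and $\beta$.
\end{theorem}

In particular, $\Delta$ colours give mixing time $O(n\log n)$ at every positive temperature. We have not tried to optimise the exponent in~(b). Combining the theorem with~\cite{GGHSV} gives a dichotomy.

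\begin{corollary}\label{cor:dich}
Let $k,\Delta\geq3$ and let $\beta\in(0,1)$ be rational. If $k\geq(1-\beta)\Delta$, then $Z(G)$ has an FPRAS on graphs of maximum degree at most $\Delta$. Otherwise it has none, unless $\mathrm{NP}=\mathrm{RP}$.
\end{corollary}

Our next theorem answers the second question for bounded degree.

\begin{theorem}\label{thm:frozen}
For every $\Delta\geq3$ there is a constant $C$ with the following property. If $G\neq K_{\Delta+1}$ is connected, with $n$ vertices and maximum degree at most $\Delta$, then Glauber dynamics on its non-frozen $(\Delta+1)$-colourings has spectral gap at least $1/(Cn)$ and mixing time at most $Cn^2$.
\end{theorem}

By the examples of~\cite{BBP}, the order $n^2$ is best possible for every $\Delta\geq3$. The theorem fails for $\Delta=2$, since $3$-colourings of a path need order $n^3\log n$ steps~\cite{DGJ}. Our constant $C$ grows very quickly with $\Delta$, and we do not obtain a bound that is polynomial in $n$ for unbounded degree.

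Both theorems rest on a Poincar\'e inequality whose constant is inversely proportional to $k-(1-\beta)\Delta$ (Lemma~\ref{lem:main}). Its starting point is Mizgerd's inequality for $3$-colourings, quoted below as Theorem~\ref{thm:miz}. A Potts configuration is a uniform colouring of a random subgraph, as in the algorithm of Wang, Swendsen and Koteck\'y~\cite{WSK}. One cannot simply average Mizgerd's bound over this subgraph: its degrees may exceed $k$, and Jensen's inequality points the wrong way. Our main new step is to estimate the loss in Jensen's inequality edge by edge. The resulting terms combine to exactly $k-(1-\beta)\Delta$. For Theorem~\ref{thm:frozen} there is a further obstacle, since single-vertex moves are blocked in frozen regions. We overcome it by comparison with a one-dimensional kinetically constrained model.

\section{Preliminaries}\label{sec:prel}

We write $d(v)$ for the degree of $v$, $N^r[v]$ for the set of vertices within distance $r$ of $v$, and $N[v]=N^1[v]$. A \emph{pinning} is a configuration $\tau$ of a set $\Lambda\subseteq V$ with $\mu(\sigma_\Lambda=\tau)>0$, and $\mu^\tau$ is $\mu$ conditioned on $\sigma_\Lambda=\tau$. Norms and inner products are those of $L^2(\mu)$ unless stated otherwise.

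\subsection{Variance and mixing time}

For $W\subseteq V$, let $P_Wf=\mu(f\mid\sigma_{V\sm W})$, and put
\[
D_W(f)=\|f-P_Wf\|^2,\qquad \cE(f)=\sum_{v\in V}D_{\{v\}}(f).
\]
The quantity $D_W(f)$ increases with $W$. If $W$ and $W'$ are disjoint and no edge joins them, then their colours are independent given the rest, and $P_WP_{W'}=P_{W\cup W'}$. We often use the Efron--Stein inequality: the variance of a function of independent variables is at most the sum of its expected variances in the individual variables.

The mixing time $\tmix$ is the first time at which the chain is within total variation distance $1/4$ of equilibrium from every initial state. Glauber dynamics has the positive semidefinite transition matrix $\frac1n\sum_vP_{\{v\}}$. Thus, if $\Var_\mu(f)\leq K\cE(f)$ for all $f$, its spectral gap is at least $1/(Kn)$ and
\begin{equation}\label{eq:mix}
\tmix\leq\lceil Kn\log(4/\mu_{\min})\rceil,
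\end{equation}
where $\mu_{\min}$ is the least positive value of $\mu$; see~\cite{LPW}. The same applies on a communicating class.

The chain in~\cite{BBP} proposes a uniform colour and rejects it if a neighbour has it. Its matrix is $I-\frac1n\sum_v\frac{a_v}{k}(I-P_{\{v\}})$, where $a_v\in[k]$ counts the colours missing from the neighbours of $v$. This is positive semidefinite, and its gap is at least $1/k$ times that of our chain. So Theorem~\ref{thm:frozen} holds for both versions.

We use the following case of a theorem of Chen, Liu and Vigoda.

\begin{theorem}[\cite{CLV}]\label{thm:clv}
Fix $k,\Delta\geq3$, $0<\beta<1$ and $\eta\geq1$. Suppose that for every pinning $\tau$ and all functions $g_v:[k]\to\mathbb R$,
\[
\Var_{\mu^\tau}\Big(\sum_vg_v(\sigma_v)\Big)\leq\eta\sum_v\Var_{\mu^\tau}\big(g_v(\sigma_v)\big).
\]
Then $\tmix=O(n\log n)$, with a constant depending only on $k$, $\Delta$, $\beta$ and $\eta$.
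\end{theorem}

The displayed condition is spectral independence~\cite{ALO}, in its variance form. The other hypotheses of~\cite{CLV} hold because every configuration has positive weight, and every colour has conditional probability at least $\beta^\Delta/k$ at an unpinned vertex.

\subsection{Two-coloured clusters}

The definitions in this subsection follow~\cite{Miz}. Let $\sigma$ be a colouring of a graph $H$, and let $\Lambda$ be a set of \emph{marked} vertices. For a pair of colours $\alpha$, put $V_\alpha=\sigma^{-1}(\alpha)$. The components of $H[V_\alpha]$ are the \emph{$\alpha$-clusters}. A cluster is \emph{free} if it is a tree with no marked vertex. \emph{Flipping} a cluster exchanges its two colours. We write $\sigma^T$ for the result of flipping a cluster $T$, and $\sigma^J$ for the result of flipping every member of a set $J$ of $\alpha$-clusters. The colourings $\sigma^J$ form the \emph{$\alpha$-cube} of $\sigma$. On this cube a function $f$ has a Fourier expansion
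\[
f(\sigma^J)=\sum_S(-1)^{|S\cap J|}\hat f_\alpha(S),
\]
where $S$ ranges over sets of $\alpha$-clusters. The squares $\hat f_\alpha(S)^2$ do not depend on the base point $\sigma$ within the cube.

If $S$ contains a free cluster, let $T_S$ be a smallest one, with ties broken by a fixed order on vertex sets. \emph{Sums involving $T_S$ run only over such $S$.} Define
\[
L^H_\alpha f(\sigma)=\sum_S\frac{\hat f_\alpha(S)}{|T_S|},\qquad L^H=\sum_\alpha L^H_\alpha .
\]
On each cube $L_\alpha^H$ is diagonal in the Fourier basis. Hence it is self-adjoint and positive semidefinite for the uniform measure on colourings of $H$. We write $e_H(X,Y)$ for the number of edges of $H$ between disjoint sets $X$ and $Y$.

\begin{theorem}[Mizgerd~{\cite[Lemma~2.2]{Miz}}]\label{thm:miz}
Let $\sigma$ be a uniformly random $3$-colouring of a $3$-colourable graph $H$. For every set of marked vertices and every function $f$,
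\[
\E\,(L^Hf)^2\geq\E\sum_\alpha\sum_S\frac{|T_S|+2-e_H(T_S,V(H)\sm T_S)}{2|T_S|^2}\,\hat f_\alpha(S)^2 .
\]
\end{theorem}

\subsection{Recolouring with $\Delta+1$ colours}

Here $\beta=0$, and $\Omega$ is the set of $k$-colourings of $G$. Our first claim uses the classical argument for Kempe changes~\cite{LM}.

\begin{claim}\label{cl:kempe}
If $k\geq\Delta+1$, any two colourings that agree on $\Lambda$ are joined by flips of free clusters.
\end{claim}
\begin{proof}
We use induction on the number of unmarked vertices. Let $v$ be one. The restrictions of the two colourings to $G-v$ are joined by such flips, and we lift each flip to $G$. Let $T$ be the free $\alpha$-cluster of $G-v$ to be flipped.

If $v\notin V_\alpha$, or $v$ has no neighbour in $T$, we flip $T$. Otherwise, if $v$ has only one neighbour in $V_\alpha$, we flip the free cluster $T\cup\{v\}$. In the remaining case two neighbours of $v$ share a colour, so some colour outside $\alpha$ is missing from $N[v]$. We give it to $v$ and then flip $T$. At the end we give $v$ its target colour. Each recolouring of $v$ alone is a flip of a free singleton.
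\end{proof}

\begin{claim}\label{cl:paths}
Let $W\subseteq V$, and let $\mathcal B$ be a family of vertex sets of size at most $b$. Let $\cP$ be a set of pairs of colourings, each joined by a sequence of colourings in which every step changes colours only in $W\cap B$ for some $B\in\mathcal B$. Then
\[
\frac1{|\Omega|}\sum_{(\sigma,\sigma')\in\cP}(f(\sigma)-f(\sigma'))^2\leq k^{3|W|+b}\sum_{B\in\mathcal B}D_B(f).
\]
\end{claim}
\begin{proof}
Fix the colours outside $W$. There are at most $k^{2|W|}$ pairs, and a shortest sequence for each has at most $k^{|W|}$ steps, all distinct. Apply the Cauchy--Schwarz inequality to each sequence, and sum over the colours outside $W$. Finally, the sum of the squared differences of $f$ over all unordered pairs that agree outside $B$ is at most $k^b|\Omega|D_B(f)$.
\end{proof}

For the next two claims, $G$ is as in Theorem~\ref{thm:frozen} and $k=\Delta+1$.

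\begin{claim}\label{cl:thaw}
For every colouring $\sigma$ and vertex $x$, there is a colouring that agrees with $\sigma$ outside $N^2[x]$ and in which $x$ is not frozen.
\end{claim}
\begin{proof}
If $d(x)<\Delta$, take $\sigma$ itself. Otherwise $x$ has two non-adjacent neighbours, since $G$ is connected and is not $K_{\Delta+1}$. Uncolour $N^2[x]$, give these two neighbours the same colour, and complete the colouring greedily.
\end{proof}

We also need the Key Lemma and Main Theorem of Cambie, Cames van Batenburg, Cranston, van den Heuvel and Kang~\cite{CCCHK}. Let $H$ be connected, and let every vertex $v$ have a list of at least $d_H(v)+1$ colours. Suppose that some list has size at least $d_H(v)+2$, or that $H$ has a vertex of degree at least $3$. Then any two list colourings, each with a vertex that can be recoloured, are joined by single-vertex recolourings.

\begin{claim}\label{cl:local}
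Suppose that $G[W]$ is connected and $W\supseteq N[x]$ for some $x$. Let $\cP_W$ be the set of pairs of colourings that agree outside $W$ and both have a non-frozen vertex in $W$. Then
\[
\frac1{|\Omega|}\sum_{(\sigma,\sigma')\in\cP_W}(f(\sigma)-f(\sigma'))^2\leq k^{3|W|+1}\sum_{v\in W}D_{\{v\}}(f).
\]
\end{claim}
\begin{proof}
Give each $v\in W$ the list of colours missing from its neighbours outside $W$. It has at least $d_{G[W]}(v)+1+\Delta-d(v)$ elements. Either $d(x)<\Delta$ or $d_{G[W]}(x)\geq3$, so the quoted result applies to $G[W]$. Now use Claim~\ref{cl:paths}, with singletons as the sets $B$.
\end{proof}

\section{A Poincar\'e inequality up to the threshold}\label{sec:poinc}

In this section $0\leq\beta<1$, and we assume that
\[
\gamma:=k-p\Delta>0,\qquad\text{where }p:=1-\beta .
\]
Sample $\sigma$ from $\mu$, and form $A\subseteq E$ by keeping each non-monochromatic edge independently with probability $p$. If $\sigma$ is a colouring of $(V,A)$, the outcome $(\sigma,A)$ has probability
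\begin{equation}\label{eq:joint}
\Pr(\sigma,A)=p^{|A|}\beta^{|E\sm A|}/Z(G),
\end{equation}
and all other outcomes have probability $0$. In particular, given $A$, the configuration $\sigma$ is a uniform colouring of $(V,A)$. Fix a set $\Lambda$ of marked vertices. Clusters and cubes now refer to the graph $(V,A)$, which we abbreviate to $A$.

The goal of the section is the following lemma.

\begin{lemma}\label{lem:main}
For every pinning $\tau$ of $\Lambda$ and every function $f$ of the configuration,
\[
\Var_{\mu^\tau}(f)\leq\frac1{2\gamma}\,\E\bigg[\sum_\alpha\ \sum_{T\text{ free $\alpha$-cluster}}\frac{(f(\sigma)-f(\sigma^T))^2}{|T|}\ \bigg|\ \sigma_\Lambda=\tau\bigg].
\]
\end{lemma}

Define $Lf(\sigma)=\E[L^Af(\sigma)\mid\sigma]$. Since $\langle g,Lf\rangle=\E[g\,L^Af]$, the operator $L$ is self-adjoint and positive semidefinite on $L^2(\mu)$. We will show that $\|Lf\|^2\geq\frac\gamma2\langle f,Lf\rangle$.

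Fix $f$. For a weight $w(T)$ on free $\alpha$-clusters, which may also depend on $\sigma$, $A$ and $\alpha$, write
\[
\Phi(w)=\E\sum_\alpha\sum_S\frac{w(T_S)}{|T_S|^2}\,\hat f_\alpha(S)^2 .
\]
This is linear and monotone in $w$. Parseval's identity on each cube gives
\begin{equation}\label{eq:pars}
\sum_\alpha\E(L^A_\alpha f)^2=\Phi(1),\qquad\langle f,Lf\rangle=\Phi(|T|).
\end{equation}

The first step passes from three colours to $k$ colours. It is the calculation in the proof of~\cite[Theorem~2.1]{Miz}, with the marks retained.

\begin{lemma}\label{lem:hard}
We have $\E(L^Af)^2\geq\frac12\,\Phi\big((k-2)|T|+2-e_A(T,V\sm V_\alpha)\big)$.
\end{lemma}
\begin{proof}
Condition on $A$. If $\alpha$ and $\alpha'$ are disjoint, then $L^A_\alpha$ and $L^A_{\alpha'}$ commute, so their product is positive semidefinite. Two pairs that share one colour lie in exactly one triple $\Gamma$ of colours, and each pair lies in $k-2$ triples. Hence
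\[
\E(L^Af)^2\geq\sum_\Gamma\E\Big(\sum_{\alpha\subset\Gamma}L^A_\alpha f\Big)^2-(k-3)\sum_\alpha\E(L^A_\alpha f)^2 .
\]
Given $A$, the set $\sigma^{-1}(\Gamma)$ and the colours outside this set, $\sigma$ is a uniform $3$-colouring of the subgraph of $A$ induced by $\sigma^{-1}(\Gamma)$. Apply Theorem~\ref{thm:miz} to this subgraph. Together with~\eqref{eq:pars}, this bounds the right side from below by $\Phi(w)$, where
\[
w(T)=\sum_{c\notin\alpha}\frac{|T|+2-e_A(T,\sigma^{-1}(c))}2-(k-3)=\frac{(k-2)|T|+2-e_A(T,V\sm V_\alpha)}2 .\qedhere
\]
\end{proof}

The difference between $\E(L^Af)^2$ and $\|Lf\|^2$ is the expected variance of $L^Af$ given $\sigma$. Our next lemma bounds the influence of one edge on it. For $e\in E$ and a free $\alpha$-cluster $T$, put
\[
i_e(T)=\one[e\in A,\ e\subseteq T],\qquad o_e(T)=|e\cap T|\cdot\one[e\notin A,\ e\subseteq V_\alpha].
\]
The proof compares a cube before and after two of its clusters are merged. A comparison of this kind also arises for vertices of degree two in Mizgerd's proof of Theorem~\ref{thm:miz}. The negative term in the bound is what allows us to reach the threshold.

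\begin{lemma}\label{lem:edge}
For every $e\in E$,
\[
\beta\,\E\Big[\one[e\in A]\,(L^Af-L^{A-e}f)^2\Big]\leq\Phi\Big(\frac p2\,o_e-\beta\,i_e\Big).
\]
\end{lemma}
\begin{proof}
Both sides vanish if $\beta=0$, so assume that $\beta>0$. Let $e=uv$. When $e\in A$, deleting $e$ changes the $\alpha$-clusters only for $\alpha=\{\sigma_u,\sigma_v\}$. Thus both sides are sums over $\alpha$ of contributions from outcomes with $e\subseteq V_\alpha$. We divide these outcomes into groups and compare the contributions of each group.

Fix $\alpha$, a set $A_0\subseteq E\sm\{e\}$, and an $\alpha$-cube $Q$ of $A_0$ with $e\subseteq V_\alpha$. Let $Q'=\{\sigma\in Q:\sigma_u\neq\sigma_v\}$. The group consists of the outcomes $(\sigma,A_0)$ with $\sigma\in Q$ and the outcomes $(\sigma,A_0+e)$ with $\sigma\in Q'$. By~\eqref{eq:joint}, there is $\omega>0$ such that each outcome of the first kind has probability $\beta\omega$ and each of the second kind has probability $p\omega$.

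If $Q'$ is empty, the group contributes $0$ to the left side and a non-negative amount to the right side. Otherwise $Q'$ is an $\alpha$-cube of $A_0+e$. On $Q'$, put $\delta=L^{A_0+e}_\alpha f-L^{A_0}_\alpha f$. We write $\hat f(S)$ and $T_S$ for the objects defined by $(Q,A_0)$, and $\hat f'(S)$ and $T'_S$ for those defined by $(Q',A_0+e)$. Both expansions use the same base point in $Q'$.

\smallskip
\noindent\textbf{Case 1:} $u$ and $v$ lie in the same cluster $C$ of $A_0$.

Then $Q'=Q$. Adding $e$ creates a cycle in $C$, so $i_e$ contributes nothing. After division by $p\beta\omega|Q|$, the required inequality reads
\[
\E_{Q}\,\delta^2\leq\sum_{S:\,T_S=C}\frac{\hat f(S)^2}{|C|^2},
\]
where $\E_Q$ denotes the average over $Q$. The multipliers of the two operators at $S$ are equal unless $T_S=C$. In that case they differ by at most $1/|C|$. So the inequality follows from Parseval's identity.

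\smallskip
\noindent\textbf{Case 2:} $u$ and $v$ lie in distinct clusters $C_u$ and $C_v$ of $A_0$.

Then $|Q'|=|Q|/2$. The merged cluster $C=C_u\cup C_v$ is free if and only if both $C_u$ and $C_v$ are. After division by $p\beta\omega|Q|/2$, the required inequality reads
\begin{equation}\label{eq:merge}
\E_{Q'}\,\delta^2+\sum_{S:\,T'_S=C}\frac{\hat f'(S)^2}{|C|^2}\leq\sum_{S:\,T_S\in\{C_u,C_v\}}\frac{\hat f(S)^2}{|T_S|^2}.
\end{equation}
Expand the first term by Parseval's identity. We compare the two sides separately for each set $R$ of clusters other than $C_u$ and $C_v$.

Let $M=|T_R|$, with $M=\infty$ if $R$ has no free cluster. Let $s=|C_u|$ and $t=|C_v|$, each replaced by $\infty$ if the cluster is not free. We use the convention $1/\infty=0$. Put
\[
x=\hat f(R+C_u),\qquad y=\hat f(R+C_v),\qquad z=\hat f(R+C_u+C_v).
\]
In $Q'$ the clusters $C_u$ and $C_v$ are flipped together, so $\hat f'(R)=\hat f(R)+z$ and $\hat f'(R+C)=x+y$. The Fourier coefficients of $\delta$ at $R$ and at $R+C$ are therefore
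\[
\delta_0=\frac zM-\frac z{\min(M,s,t)},\qquad
\delta_1=\frac{x+y}{\min(M,s+t)}-\frac x{\min(M,s)}-\frac y{\min(M,t)} .
\]

The coefficient $\delta_0$ vanishes unless $\min(s,t)<M$. In that case $\delta_0^2\leq z^2/\min(s,t)^2$, which is the term $S=R+C_u+C_v$ on the right of~\eqref{eq:merge}. It remains to bound $\delta_1^2$, together with the possible term $S=R+C$ on the left, by the terms $S=R+C_u$ and $S=R+C_v$ on the right.

Suppose first that $s+t$ is finite and at most $M$. Then $s,t<M$, so both terms are present on the right. Put $X=x/s$, $Y=y/t$ and $F=(x+y)/(s+t)$. Then $\delta_1=F-X-Y$, and the extra term on the left is at most $F^2$. As $F$ is a convex combination of $X$ and $Y$,
\[
X^2+Y^2-F^2-(F-X-Y)^2=2(F-X)(Y-F)\geq0,
\]
as required.

Otherwise $s+t>M$ or $s+t=\infty$. There is then no extra term on the left, and
\[
-\delta_1=\frac xs\,\phi_s+\frac yt\,\phi_t,
\]
where $\phi_r=1-r/M$ if $r<M$, and $\phi_r=0$ otherwise. We have $\phi_s+\phi_t\leq1$: if both are positive, then $s+t$ is finite and exceeds $M$. The Cauchy--Schwarz inequality gives
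\[
\delta_1^2\leq\one[s<M]\,\frac{x^2}{s^2}+\one[t<M]\,\frac{y^2}{t^2}.
\]
Each non-zero term here is present on the right of~\eqref{eq:merge}. This completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:main}]
Given $\sigma$, the edges of $A$ are chosen independently. By the Efron--Stein inequality,
\begin{align*}
\E(L^Af)^2-\|Lf\|^2&\leq\sum_{e=uv}p\beta\,\E\Big[\one[\sigma_u\neq\sigma_v]\,(L^{A+e}f-L^{A-e}f)^2\Big]\\
&=\sum_e\beta\,\E\Big[\one[e\in A]\,(L^Af-L^{A-e}f)^2\Big].
\end{align*}
Since a free cluster is a tree, $\sum_ei_e(T)=|T|-1$. Put $o(T)=\sum_eo_e(T)$. Lemmas~\ref{lem:hard} and~\ref{lem:edge} give
\[
\|Lf\|^2\geq\tfrac12\,\Phi\Big((k-2)|T|+2-e_A(T,V\sm V_\alpha)+2\beta(|T|-1)-p\,o(T)\Big).
\]

For fixed $\alpha$, condition on $\sigma$ and on the edges of $A$ inside $V_\alpha$. This determines the $\alpha$-clusters and the coefficients $\hat f_\alpha(S)$; here we use that $f$ does not depend on $A$. Every edge of $G$ leaving $V_\alpha$ is non-monochromatic, and still belongs to $A$ with probability $p$. So $e_A$ may be replaced by $p\,e_G$ inside $\Phi$. Counting the ends of edges of $G$ in $T$, we have
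\[
\sum_{v\in T}d(v)=2(|T|-1)+o(T)+e_G(T,V\sm V_\alpha).
\]
Also $(k-2)|T|+2+2\beta(|T|-1)=k|T|-2p(|T|-1)$. We obtain
\begin{equation}\label{eq:bochner}
\|Lf\|^2\geq\tfrac12\,\Phi\Big(\sum_{v\in T}(k-p\,d(v))\Big)\geq\frac\gamma2\,\Phi(|T|)=\frac\gamma2\langle f,Lf\rangle .
\end{equation}
Hence every non-zero eigenvalue of $L$ is at least $\gamma/2$.

Suppose that $Lf=0$. By~\eqref{eq:pars}, $f$ is unchanged by every flip of a free cluster, in every outcome of positive probability. If $\beta>0$, taking $A=\emptyset$ shows that $f$ is a function of $\sigma_\Lambda$. If $\beta=0$, then $A=E$ and $k\geq\Delta+1$, and Claim~\ref{cl:kempe} gives the same conclusion. Thus, for every $f$,
\[
\E\Var_\mu(f\mid\sigma_\Lambda)\leq\frac2\gamma\langle f,Lf\rangle
\leq\frac2\gamma\,\E\sum_\alpha\sum_{T\text{ free}}\frac1{|T|}\sum_{S\ni T}\hat f_\alpha(S)^2 .
\]
The innermost sum is the average of $(f(\sigma)-f(\sigma^T))^2/4$ over the cube. Flipping a free cluster does not change $\sigma_\Lambda$, so the lemma follows by applying this inequality to $f\cdot\one[\sigma_\Lambda=\tau]$.
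\end{proof}

We use Lemma~\ref{lem:main} only through the following consequence. Its first inequality, for singletons, is spectral independence.

\begin{corollary}\label{cor:si}
Let $(B_j)$ be vertex sets of size at most $b$, with each vertex in at most $a$ of them, and let $\eta=2ab(k-1)/\gamma$. For every pinning $\tau$, all functions $g_j$ of $\sigma_{B_j}$ and every function $f$,
\[
\Var_{\mu^\tau}\Big(\sum_jg_j\Big)\leq\eta\sum_j\Var_{\mu^\tau}(g_j),\qquad
\sum_j\Var_{\mu^\tau}\big(\mu^\tau(f\mid\sigma_{B_j})\big)\leq\eta\Var_{\mu^\tau}(f).
\]
\end{corollary}
\begin{proof}
We may assume that each $g_j$ has mean $0$ under $\mu^\tau$. Put $g=\sum_jg_j$. A cluster $T$ meets at most $a|T|$ of the sets, so
\[
\frac{(g(\sigma)-g(\sigma^T))^2}{|T|}\leq2a\sum_{j:\,B_j\cap T\neq\emptyset}\big(g_j(\sigma)^2+g_j(\sigma^T)^2\big).
\]
Sum over $\alpha$ and free $T$, and take the expectation given $\sigma_\Lambda=\tau$. The terms $g_j(\sigma)^2$ and $g_j(\sigma^T)^2$ contribute equally, because flipping $T$ is an involution that preserves~\eqref{eq:joint}. At most $b(k-1)$ pairs $(\alpha,T)$ have $T\cap B_j\neq\emptyset$. Lemma~\ref{lem:main} now gives the first inequality.

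For the second, take $g_j=\mu^\tau(f\mid\sigma_{B_j})$ and let $\Sigma=\sum_j\Var_{\mu^\tau}(g_j)$. Then $\Sigma$ is the covariance of $f$ and $\sum_jg_j$, and so $\Sigma^2\leq\Var_{\mu^\tau}(f)\cdot\eta\Sigma$.
\end{proof}

\section{Mixing at positive temperature}\label{sec:potts}

At the threshold $\gamma=0$, and Corollary~\ref{cor:si} does not apply directly. We move away from the threshold by gradually revealing information about $\sigma$, using the localisation method of Chen and Eldan~\cite{CE}. This strategy was applied to critical two-spin systems in~\cite{CCYZ}, and with information revealed on edges in~\cite{CJMYZ}.

Let $(B_j)$ be a finite family of vertex sets, and let $Y_j$ be a set of configurations of $B_j$. Sample $\sigma$ from $\mu$, and independently sample uniform times $\theta_j\in[0,1]$. At time $t$ we observe the set of indices $j$ with $\theta_j\leq t$ and $\sigma_{B_j}\in Y_j$, together with $\sigma_{B_j}$ for these indices. Let $\mu_t$ be the conditional law of $\sigma$ given this observation, and put $\psi(t)=\E\Var_{\mu_t}(f)$.

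\begin{lemma}\label{lem:reveal}
For $0\leq t<1$,
\[
-\psi'(t)\leq\frac1{1-t}\,\E\sum_j\Var_{\mu_t}\big(\mu_t(f\mid\sigma_{B_j})\big).
\]
\end{lemma}
\begin{proof}
There are finitely many possible observations, and $\psi$ is a rational function on $[0,1)$. An earlier observation is a random thinning of a later one, so $\mu_t(f)$ is a martingale and $\psi(t)-\psi(t+h)=\E(\mu_{t+h}(f)-\mu_t(f))^2$.

Condition on the observation at time $t$, and consider the interval $(t,t+h]$. If nothing new is revealed, the mean of $f$ changes by $O(h)$. Two or more indices are revealed with probability $O(h^2)$. For an unrevealed $j$ and $y\in Y_j$, the probability that only $j$ is revealed, with value $y$, is $\frac h{1-t}\mu_t(\sigma_{B_j}=y)+O(h^2)$. The new mean is then $\mu_t(f\mid\sigma_{B_j}=y)+O(h)$. Sum over $j$ and $y$, and let $h\to0$. Including the values $y\notin Y_j$ only increases the sum.
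\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:potts}]
Part (a) follows from Corollary~\ref{cor:si}, with singletons as the sets $B_j$, and Theorem~\ref{thm:clv}.

For (b), let $k=p\Delta$. We may assume that $E\neq\emptyset$. Take the sets $B_j$ to be the edges, and let $Y_j$ consist of the non-monochromatic configurations. Each non-monochromatic edge remains hidden at time $t$ with probability $1-t$. So, on configurations that agree with the revealed colours,
\[
\mu_t(\sigma)\ \propto\ \beta^{m(\sigma)}(1-t)^{|E|-m(\sigma)}\ \propto\ \beta_t^{\,m(\sigma)},\qquad\text{where }\beta_t=\frac\beta{1-t}.
\]
For $0<t<p$ this is a pinned antiferromagnetic Potts model with
\[
k-(1-\beta_t)\Delta=\frac{\beta t\Delta}{1-t}>0 .
\]
Lemma~\ref{lem:reveal} and Corollary~\ref{cor:si}, with $a=\Delta$ and $b=2$, give
\[
-\psi'(t)\leq\frac{4(k-1)}{\beta t}\,\psi(t).
\]
Each summand in Lemma~\ref{lem:reveal} is at most $\Var_{\mu_t}(f)$, so also $-\psi'(t)\leq|E|\psi(t)/\beta$ for $t\leq p$. Integrate the second bound up to time $p/|E|$, and the first from there to time $p$. This yields
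\[
\Var_\mu(f)=\psi(0)\leq\exp(1/\beta)\,|E|^{4(k-1)/\beta}\,\psi(p).
\]

Since $\beta_p=1$, the measure $\mu_p$ is a product measure. By the Efron--Stein inequality, $\psi(p)$ is at most the sum over $v$ of the expected variance of $f$ given $\sigma_{V\sm\{v\}}$ and the observation. Removing the observation from the conditioning can only increase each term, so $\psi(p)\leq\cE(f)$. Finally, $|E|=O(n)$ and $\log(1/\mu_{\min})=O(n)$, and~\eqref{eq:mix} gives (b).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:dich}]
The negative statement is proved in~\cite{GGHSV}. For the positive one, let $G_i$ be the spanning subgraph formed by the first $i$ edges of $G$. Then $Z(G_0)=k^n$. The ratio $Z(G_i)/Z(G_{i-1})$ is the mean, in the Potts model on $G_{i-1}$, of the variable that equals $\beta$ if the $i$th edge is monochromatic and $1$ otherwise. By Theorem~\ref{thm:potts} we can sample this model approximately in polynomial time. As the variable lies in $[\beta,1]$, polynomially many samples estimate each ratio within a factor $1\pm\varepsilon/(3|E|)$ with high probability. Multiplying the estimates gives an FPRAS.
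\end{proof}

\section{Relaxation among non-frozen colourings}\label{sec:frozen}

In this section $G$ is as in Theorem~\ref{thm:frozen}, $\beta=0$ and $k=\Delta+1$, so $\gamma=1$. The measure $\mu$ is uniform on all of $\Omega$, including the frozen colourings. The letter $C$ denotes constants that depend only on $\Delta$.

We first bound the variance using updates of closed neighbourhoods, which are never blocked. We then reduce to unions of distant balls, on which the conditional measure is a product. On such a union we can control how non-frozen vertices spread.

\begin{lemma}\label{lem:stars}
For every $f$, we have $\Var_\mu(f)\leq C\sum_vD_{N[v]}(f)$.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:reveal} to the singletons, with every colour eligible to be revealed. Each $\mu_t$ is a pinning of $\mu$, so Corollary~\ref{cor:si} gives $-\psi'(t)\leq2\Delta\psi(t)/(1-t)$. Let $U$ contain each vertex independently with probability $\theta=1/(6\Delta k^3)$. Integrating up to time $1-\theta$, we get $\Var_\mu(f)\leq\theta^{-2\Delta}\,\E D_U(f)$. The components of $G[U]$ are coloured independently given the rest. By the Efron--Stein inequality,
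\[
\Var_\mu(f)\leq\theta^{-2\Delta}\sum_{W\text{ connected}}\theta^{|W|}D_W(f).
\]

Two colourings that agree outside $W$ are joined by steps that each change colours only in $W\cap N[v]$, for some $v\in W$. Indeed, visit the vertices of $W$ in turn. Give the current vertex $v$ its target colour, and greedily recolour the neighbours that had this colour. These neighbours lie in $W$ and have not yet been visited, since the target is proper. Claim~\ref{cl:paths} therefore gives
\[
D_W(f)\leq k^{3|W|+k}\sum_{v\in W}D_{N[v]}(f).
\]
A vertex lies in at most $(3\Delta)^s$ connected sets of size $s$, and $\sum_{s\geq1}(3\Delta k^3\theta)^s=1$. The lemma follows.
\end{proof}

A \emph{net} is a maximal set $I$ of vertices at pairwise distance at least $6$. Write $U(I)=\bigcup_{x\in I}N^2[x]$. The next proof is the argument of Anshu, Arad and Vidick~\cite{AAV} for the detectability lemma.

\begin{lemma}\label{lem:nets}
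There are nets $I_1,\dots,I_r$, with $r\leq C$, such that $\Var_\mu(f)\leq C\sum_jD_{U(I_j)}(f)$ for every $f$.
\end{lemma}
\begin{proof}
Partition $V$ into $r\leq C$ classes, each consisting of vertices at pairwise distance at least $6$, and extend the $j$th class to a net $I_j$. List the vertices as $v_1,\dots,v_n$, one class after another, and write $P_i=P_{N[v_i]}$. Let $f_0=f-\mu(f)$ and $f_i=P_if_{i-1}$.

We have $f_i-P_if_i=0$. Consider how $\|f_l-P_if_l\|$ changes at a step $l>i$. If $v_l\notin N^3[v_i]$, then $P_l$ commutes with $P_i$, and the norm does not increase. In any case it increases by at most $\|f_l-f_{l-1}\|$. By Lemma~\ref{lem:stars} and the Cauchy--Schwarz inequality,
\[
\|f_n\|^2\leq C\sum_i\|f_n-P_if_n\|^2\leq C'\sum_l\|f_l-f_{l-1}\|^2=C'\big(\|f_0\|^2-\|f_n\|^2\big).
\]
Thus $\|f_n\|\leq\rho\|f_0\|$ for some $\rho=\rho(\Delta)<1$.

The product of the $P_i$ over the $j$th class is $P_{U_j}$ for a set $U_j\subseteq U(I_j)$. Telescoping the product of these contractions gives
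\[
(1-\rho)\|f_0\|\leq\|f_0-f_n\|\leq\sum_j\|f_0-P_{U_j}f_0\|\leq\sum_jD_{U(I_j)}(f)^{1/2}.\qedhere
\]
\end{proof}

We next need a lemma on product measures. It is a block version of the spectral gap bound for the one-dimensional Fredrickson--Andersen model; see~\cite{CMRT} for such models. We include a proof by Nachtergaele's martingale method~\cite{Nach}.

Let $X_1,\dots,X_N$ be independent random variables with finitely many values, where $N\geq2$. Each value is either \emph{good} or \emph{bad}. For an interval $J$ of indices, let $\cG_J$ be the event that $X_i$ is good for some $i\in J$. Define $\Pi_Jf=\E[f\mid(X_i)_{i\notin J},\,\cG_J]$ on $\cG_J$, and $\Pi_Jf=f$ outside $\cG_J$.

\begin{lemma}\label{lem:fa}
If each $X_i$ is bad with probability at most $\varepsilon=1/100$, then, in $L^2$ of the product measure,
\[
\|f-\Pi_{[1,N]}f\|^2\leq12\sum_{i=1}^{N-1}\|f-\Pi_{[i,i+1]}f\|^2 .
\]
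\end{lemma}
\begin{proof}
The $\Pi_J$ are orthogonal projections. They commute for disjoint intervals, and $\Pi_J\Pi_{J'}=\Pi_{J'}\Pi_J=\Pi_{J'}$ if $J\subseteq J'$. Let $R_1$ be the identity and let $R_i=\Pi_{[1,i]}$ for $i\geq2$. For $1\leq i<N$, put $F_i=R_i-R_{i+1}$ and $Q_i=\Pi_{[i,i+1]}$. The $F_i$ are mutually orthogonal projections whose sum is $R_1-R_N$.

We first show that
\begin{equation}\label{eq:angle}
\|Q_i\phi\|\leq\tfrac12\|\phi\|\qquad\text{whenever }\phi=F_i\phi .
\end{equation}
Since $Q_1F_1=0$, assume that $i\geq2$. We may fix $X_{i+2},\dots,X_N$. Then $\phi$ has mean $0$ and vanishes outside $\cG_{[1,i+1]}$. On the event $\cG=\cG_{[1,i]}$ it equals a function $a$ of $X_{i+1}$. As $\cG$ is independent of $X_{i+1}$,
\[
\|a\|\leq\frac{\|\phi\|}{\sqrt{1-\varepsilon}},\qquad
|\E a|=\frac{|\E[\phi\one_{\cG^c}]|}{\Pr(\cG)}\leq\frac{\sqrt\varepsilon\,\|\phi\|}{1-\varepsilon}.
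\]
Let $B$ be the event that $X_i$ is bad, and let $a_0=a-\E a$. Then
\[
\phi=\E a+a_0\one_{B^c}+a_0\one_B-a\one_{\cG^c}+\phi\one_{\cG^c}.
\]
The projection $Q_i$ annihilates the second term. The third and fourth terms each have norm at most $\sqrt\varepsilon\|a\|$. The last term is supported on $B\cap\cG_{[i,i+1]}$, and $\Pr(B\mid\cG_{[i,i+1]})\leq\varepsilon$. By the Cauchy--Schwarz inequality, its image under $Q_i$ has norm at most $\sqrt\varepsilon\|\phi\|$. Altogether $\|Q_i\phi\|\leq5\sqrt\varepsilon\|\phi\|$, which is~\eqref{eq:angle}.

The projection $Q_i$ commutes with $R_j$ for every $j\neq i$. Hence $Q_iF_if$ lies in the range of $F_{i-1}+F_i$, where $F_0=0$. Therefore
\begin{align*}
\|F_if\|^2&=\langle F_if,f-Q_if\rangle+\langle Q_iF_if,(F_{i-1}+F_i)f\rangle\\
&\leq\|F_if\|\Big(\|f-Q_if\|+\tfrac12\|(F_{i-1}+F_i)f\|\Big).
\end{align*}
Let $\Sigma=\sum_i\|F_if\|^2=\|f-R_Nf\|^2$. Summing over $i$ and using the Cauchy--Schwarz inequality, we get
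\[
\Sigma\leq\Big(\Sigma\sum_i\|f-Q_if\|^2\Big)^{1/2}+\frac\Sigma{\sqrt2}.
\]
The lemma follows, as $(1-1/\sqrt2)^{-2}<12$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:frozen}]
Let $\Omega_0$ be the set of non-frozen colourings, and let $\pi$ be uniform on $\Omega_0$. This set is non-empty by Claim~\ref{cl:thaw}. It is closed under the dynamics, and the dynamics on it is irreducible by~\cite{FJP}. By adjusting $C$, we may assume that $n$ is large in terms of $\Delta$.

Let $f$ be a function on $\Omega_0$, and fix a vertex $v_0$. For $\sigma\in\Omega_0$, put $\sigma^*=\sigma$. For frozen $\sigma$, let $\sigma^*$ be given by Claim~\ref{cl:thaw} with $x=v_0$. Extend $f$ to $\Omega$ by setting $f(\sigma)=f(\sigma^*)$. Frozen colourings do not contribute to $\cE(f)$, so $\cE(f)$ equals $\mu(\Omega_0)$ times the corresponding form for $\pi$. Moreover, $\Var_\mu(f)\geq\mu(\Omega_0)\Var_\pi(f)$. It is therefore enough to show that $\Var_\mu(f)\leq C\cE(f)$. This gives the spectral gap, and then~\eqref{eq:mix} gives the mixing time because $|\Omega_0|\leq k^n$. By Lemma~\ref{lem:nets}, it suffices to prove
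\begin{equation}\label{eq:goal}
D_U(f)\leq C\,\cE(f)
\end{equation}
for $U=U(I)$, where $I$ is any net.

Let $\cG$ be the event that some vertex of $I$ is not frozen, and put $h=\mu(f\mid\sigma_{V\sm U},\,\cG)$. By Claim~\ref{cl:thaw}, this is defined for every value of $\sigma_{V\sm U}$. We regard it as a function of $\sigma_{V\sm U}$ on all of $\Omega$, so that $D_U(f)\leq\|f-h\|^2$. We bound the contributions of $\cG$ and of its complement separately.

\smallskip
\noindent\textbf{Part 1:} We prove that $\|(f-h)\one_\cG\|^2\leq C\cE(f)$.

Every vertex is within distance $5$ of $I$. So joining the vertices of $I$ that are at distance at most $11$ produces a connected graph. The cube of a connected graph has a Hamiltonian path~\cite{Sek}. Hence we can order $I$ so that consecutive vertices are at distance at most $33$ in $G$.

Given $\sigma_{V\sm U}$, the balls $N^2[x]$ with $x\in I$ are coloured independently. By Claim~\ref{cl:thaw}, each centre $x$ is non-frozen with conditional probability at least $p_0=k^{-\Delta^2-1}$. Choose $\ell=\ell(\Delta)$ with $(1-p_0)^\ell\leq1/100$. As $n$ is large, we can cut the ordered net into $N\geq2$ consecutive groups, each of size between $\ell$ and $2\ell$. Let $X_i$ be the colouring of the balls whose centres are in the $i$th group, and call it good if one of these centres is not frozen.

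We apply Lemma~\ref{lem:fa} conditionally on $\sigma_{V\sm U}$, and then average. Since $\Pi_{[1,N]}f=h$ on $\cG$, this gives
\[
\|(f-h)\one_\cG\|^2\leq12\sum_i\|f-\Pi_{[i,i+1]}f\|^2 .
\]
Let $W_i$ be the union of the balls $N^{33}[x]$ over the centres $x$ in groups $i$ and $i+1$. It is connected, has size at most $C$, and contains a closed neighbourhood. The projection $\Pi_{[i,i+1]}$ averages over certain classes of colourings and fixes all other values. Any two colourings in one such class form a pair in $\cP_{W_i}$. Claim~\ref{cl:local} thus gives
\[
\|f-\Pi_{[i,i+1]}f\|^2\leq C\sum_{v\in W_i}D_{\{v\}}(f).
\]
Each vertex lies in at most $C$ of the sets $W_i$, which completes Part~1.

\smallskip
\noindent\textbf{Part 2:} We prove that $\|(f-h)\one_{\cG^c}\|^2\leq C\cE(f)$.

For each $\sigma\notin\cG$, choose a vertex $v$ that is not frozen in $\sigma^*$, taking $v=v_0$ if $\sigma$ is frozen. Choose $x\in I$ within distance $5$ of $v$, and let $\sigma'$ be given by Claim~\ref{cl:thaw} applied to $\sigma$ and $x$. Then $\sigma'\in\cG$ and $h(\sigma')=h(\sigma)$, so
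\[
(f(\sigma)-h(\sigma))^2\leq2\big(f(\sigma^*)-f(\sigma')\big)^2+2\big(f(\sigma')-h(\sigma')\big)^2 .
\]
The vertex $x$ is the only non-frozen vertex of $I$ in $\sigma'$. Hence $\sigma'$ determines $x$, and it determines $\sigma$ up to $k^{\Delta^2+1}$ choices.

Now sum over $\sigma\notin\cG$ and divide by $|\Omega|$. The second terms contribute at most $C\|(f-h)\one_\cG\|^2$, which Part~1 bounds by $C\cE(f)$. For the first terms, note that $(\sigma^*,\sigma')\in\cP_{N^7[x]}$ and that each pair occurs at most $C$ times. By Claim~\ref{cl:local}, they contribute at most
\[
C\sum_{x\in I}\ \sum_{u\in N^7[x]}D_{\{u\}}(f)\leq C'\cE(f).
\]
This proves~\eqref{eq:goal}, and with it the theorem.
\end{proof}

\end{document}
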